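\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\rk{\operatorname{rk}}
\def\ch{\operatorname{ch}}
\def\im{\operatorname{im}}
\def\id{\operatorname{id}}
\def\End{\operatorname{End}}
\def\Div{\operatorname{div}}
\def\Cl{\operatorname{Cl}}
\def\frg{{\mathfrak g}}
\def\frh{{\mathfrak h}}
\def\frk{{\mathfrak k}}
\def\frn{{\mathfrak n}}
\def\frp{{\mathfrak p}}
\def\frs{{\mathfrak s}}
\def\frt{{\mathfrak t}}
\def\cA{{\mathcal A}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\cW{{\mathcal W}}
\def\sI{{\mathsf I}}
\def\sJ{{\mathsf J}}
\def\sx{{\mathsf x}}
\def\sz{{\mathsf z}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\punkt{{\mathord{\,\cdot\,}}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
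\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem*{Dfn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title{Scalar Curvature Estimates\\near Metrics with Parallel Alternating Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that strong area-extremality survives all $C^2$-small perturbations
of two kinds of metrics and of their products. The first kind are Goette's
metrics with parallel alternating torsion and nonzero Euler number, provided
that the curvature operator is positive on the holonomy algebra. The second
kind are all symmetric spaces of compact type, with no condition on the rank.
The perturbed metrics are subject to no condition on torsion, holonomy or the
sign of the curvature operator.

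As a consequence, every metric near a normal homogeneous metric on a quotient
of a compact semisimple Lie group is strongly length-extremal.
\end{abstract}

\maketitle

Llarull~\cite{Llarull} discovered that one cannot increase the scalar
curvature of a round sphere without shrinking some area. Gromov~\cite{Gromov}
asked which other metrics share this property, and suggested that one should
also compare with other manifolds by means of maps.

Let~$M$ and~$N$ be closed, connected and oriented. We call a smooth
map~$f\colon N\to M$ {\em admissible\/} if~$w_2(N)=f^*w_2(M)$ and if its
$\hat A$-degree $\bigl(\hat A(N)\,f^*(M)\bigr)[N]$ is nonzero, where~$(M)$ is
the orientation class. The identity is always admissible. We write~$\kappa$
and~$\bar\kappa$ for the scalar curvatures of metrics~$g$ on~$M$
and~$\bar g$ on~$N$.

\begin{Dfn}
  We say that~$g$ is {\em strongly area-extremal in the sense of Gromov\/} if
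  for every admissible map~$f\colon(N,\bar g)\to(M,g)$, the inequalities
  \begin{equation*}
    \bar g\ge f^*g\quad\text{on }\Lambda^2TN
    \qquad\text{and}\qquad\bar\kappa\ge\kappa\circ f
  \end{equation*}
  force~$\bar\kappa=\kappa\circ f$ and force~$f$ to be a Riemannian
  submersion. If this is required only when~$\bar g\ge f^*g$ on~$TN$, we say
  that~$g$ is {\em strongly length-extremal in the sense of Gromov.\/}
\end{Dfn}

After work of Min-Oo~\cite{MinOo}, Goette and Semmelmann treated K\"ahler
metrics of positive Ricci curvature~\cite{GS2} and metrics with nonnegative
curvature operator and nonzero Euler number~\cite{GS}; see also
Listing~\cite{Listing}. Goette extended the second result to connections with
torsion.

\begin{thm}[Goette, \cite{Goette}]\label{GoetteThm}
  Suppose that~$(M,g)$ carries a metric connection with parallel and
  alternating torsion whose curvature operator is nonnegative, and that the
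  Ricci tensor satisfies~$0<2\operatorname{Ric}<\kappa\,g$.
  If~$\chi(M)>0$, then~$g$ is strongly area-extremal in the sense of Gromov.
  For~$f=\id$, it suffices that the Hodge-Dirac operator has nonzero index on
  some parallel Dirac subbundle of~$\Lambda^\bullet T^*M$.
\end{thm}

The hypotheses are restrictive in two ways. First, the index vanishes
on~$G/H$ as soon as~$\rk G-\rk H>1$. For compact symmetric spaces, this
obstacle was recently overcome by Cecchini, Lockman, Tony and
Zeidler~\cite{CLTZ}, and for semisimple Lie groups independently by Sun and
Sun~\cite{SS}. Their arguments build on the use of spectral flow
in~\cite{LSW} and of family indices in~\cite{LZ}, \cite{FSS}. Second, except
on spherical space forms, the geometric hypotheses of all these results are
destroyed by a generic perturbation of the metric. In dimension four, Bettiol
and Goodman~\cite{BG} found a criterion that applies to a whole neighbourhood
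of the Fubini-Study metric on~$\C P^2$.

Our main result relaxes both restrictions at once.

\begin{thm}\label{MainThm}
  Let~$(M,g_0)$ be closed, connected and oriented, of dimension~$m\ge3$.
  Assume that its universal covering is a Riemannian product~$M_1\times M_2$,
  where either factor may be a point, such that
  \begin{enumerate}
  \item $M_1$ is closed with~$\chi(M_1)\ne0$, and carries a metric
    connection~$\nabla'$ with parallel and alternating torsion whose curvature
    operator~$R'$ is positive definite on the holonomy algebra at every point;
  \item $M_2$ is a symmetric space of compact type.
  \end{enumerate}
  Then every smooth metric in some $C^2$-neighbourhood of~$g_0$ is strongly
  area-extremal in the sense of Gromov.
\end{thm}

Note that~$R'$ is symmetric and takes values in the holonomy algebra, so it is
nonnegative under assumption~(1). There is no index condition on~$M$: its
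Euler number vanishes whenever~$M_2=G/K$ with~$\rk G>\rk K$. The theorem is
proved in Section~\ref{ProofSect}, and the following consequence in
Section~\ref{HomoSect}.

\begin{cor}\label{HomoCor}
  Let~$g_0$ be a normal homogeneous metric on an oriented quotient~$M=G/H$ of
  a compact connected Lie group, with~$\dim M\ge3$.
  \begin{enumerate}
  \item If~$\rk G=\rk H$, then all metrics $C^2$-close to~$g_0$ are strongly
    area-extremal in the sense of Gromov.
  \item If~$G$ is semisimple and~$H$ is arbitrary, then all metrics
    $C^2$-close to~$g_0$ are strongly length-extremal in the sense of Gromov.
  \end{enumerate}
\end{cor}

Part~(2) applies for example to the Aloff-Wallach spaces and to the Berger
space~$SO(5)/SO(3)$. Sun and Dai~\cite{SD} compared~$g_0$ itself with
homogeneous metrics.

\begin{rem}
  Only~$g$ is assumed to be close to~$g_0$; the manifold~$N$, the
  metric~$\bar g$ and the map~$f$ are arbitrary. The metrics in
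  Theorem~\ref{GoetteThm} have nonnegative sectional curvature. By contrast,
  if~$g_0$ has a flat tangent plane, then the neighbourhood in
  Theorem~\ref{MainThm} contains metrics with sectional curvature of both
  signs. On a compact semisimple group, it also contains all sufficiently
  small Cheeger deformations of a bi-invariant metric along subgroups. These
  are normal homogeneous, and their rank difference can be arbitrarily large.
\end{rem}

\begin{rem}
  One would like to delete the index condition from Theorem~\ref{GoetteThm}
  altogether, and we do not achieve this. For instance, we do not decide
  whether the Berger space is area-extremal, or whether every metric with
  nonnegative curvature operator on~$S^{4k+3}$ is. Theorem~\ref{MainThm} also
  gives no neighbourhood when~$R'$ degenerates on the holonomy algebra, or for
  the nonsymmetric odd-dimensional spaces that~\cite{Goette} treats by a
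  mod~$2$ index. We do not estimate the size of our neighbourhoods.
\end{rem}

\begin{rem}
  Let us describe the method. A sharp Bochner argument makes the relevant
  harmonic spinors~$\psi_a$ parallel, and this property is lost when the
  metric moves. Goette adds a three-form to the Dirac operator. We add
  endomorphism-valued forms of all positive degrees, and choose them so that
  the~$\psi_a$ become parallel again. Degree zero must be avoided, because the
  derivative of such a term is not controlled by areas. The resulting linear
  equations are obstructed if the spinors~$\psi_a$ and~$c(e_i)\psi_a$ are
  linearly dependent, as happens on flag manifolds. The main step, in
  Section~\ref{EnlargeSect}, is to enlarge the twisting bundle, without
  changing the index or losing sharpness, until all obstructions disappear.
\end{rem}

\section{Modified Dirac Operators}\label{DiracSect}
We set up Dirac operators coupled to superconnections without a term of degree
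zero, and isolate the part of their Bochner formula that comes from~$M$.

Let~$S$ be the complex spinor bundle of~$(M,g)$, with Clifford
multiplication~$\gamma$. Let~$E$ be a $\Z_2$-graded Hermitian bundle with
grading operator~$\Gamma_E$ and an even unitary connection~$\nabla^E$. If~$M$
is not spin, then~$S$ and~$E$ exist only locally, with the same sign
ambiguity. The bundles~$S\otimes E$ and~$\End E$ are then still global, and so
is~$SN\otimes f^*E$ for admissible~$f$.

Put~$c(v)=\gamma(v)\otimes\Gamma_E$ and~$c_i=c(e_i)$ for an orthonormal
frame~$(e_i)$. This makes~$S\otimes E$ a module over
\begin{equation*}
  \cA=\Cl(TM)\mathbin{\hat\otimes}\End E=\cA^0\oplus\cA^1\;.
\end{equation*}
If~$m$ is even, then~$S\otimes E$ is graded, and~$\cA^0$ and~$\cA^1$ are its
even and odd endomorphisms. If~$m$ is odd, then each of~$\cA^0$ and~$\cA^1$
maps isomorphically onto~$\End(S\otimes E)$. In that case, all parity
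conditions on elements and subspaces of~$S\otimes E$ below are void, and an
``odd operator'' is any operator, regarded as an element of~$\cA^1$.

Each element of~$\cA^p$ has the form~$c(\omega)$ for a unique
$\End E$-valued form~$\omega$ of total parity~$p$. The component of degree
zero is its {\em constant term.\/} It is the orthogonal projection
onto~$(\End E)^p$ for the trace inner product.

\begin{Definition}
  A {\em twisting\/} consists of~$(E,\nabla^E)$ and a selfadjoint
  section~$\delta=c(\omega)$ of~$\cA^1$ without constant term. We put
  \begin{equation*}
    \delta_v=-\tfrac12\bigl(c(v)\,\delta+\delta\,c(v)\bigr)=c(\iota_v\omega)\;,
    \qquad\nabla_v=\nabla^{S\otimes E}_v+\delta_v\;,
    \qquad D=D^E+\delta\;,
  \end{equation*}
  where~$\nabla^{S\otimes E}$ and the twisted Dirac operator~$D^E$ are defined
  by the Levi-Civita connection and~$\nabla^E$.
\end{Definition}

The connection~$\nabla$ is unitary. In pointwise computations, vector fields
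are taken to be Levi-Civita parallel at the point in question. Then
\begin{equation}\label{GreenFormel}
  D\,c(v)+c(v)\,D=-2\nabla_v
  \qquad\text{and}\qquad
  \<D\sigma,\sigma'\>-\<\sigma,D\sigma'\>=\Div\<c(\punkt)\sigma,\sigma'\>\;.
\end{equation}
Moving the one-form part of~$\omega$ into~$\nabla^E$ changes neither~$D$
nor~$\nabla$. For the rest of this section we assume that this has been done,
so that~$\omega$ has only components of degree at least two. We have
\begin{align*}
  D^2&=(D^E)^2+\sum_i\bigl(c_i(\nabla^{S\otimes E}_i\delta)
    -2\delta_i\nabla^{S\otimes E}_i\bigr)+\delta^2\;,\\
  \nabla^*\nabla&=(\nabla^{S\otimes E})^*\nabla^{S\otimes E}
    -\sum_i\bigl((\nabla^{S\otimes E}_i\delta_i)
    +2\delta_i\nabla^{S\otimes E}_i+\delta_i^2\bigr)\;.
\end{align*}
If~$R^E$ is the curvature of~$\nabla^E$, we obtain
\begin{equation}\label{BLWFormel}
  D^2=\nabla^*\nabla+\frac\kappa4+c(R^E+d^E\omega)+\delta^2+\sum_i\delta_i^2\;.
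\end{equation}
For general superconnections, this formula is due to Getzler~\cite{Getzler};
see~\cite{AF} for three-forms.

Throughout, $L$ denotes a symmetric endomorphism of a tangent space of~$M$
with eigenvalues~$\lambda_i\ge0$ such that~$\lambda_i\lambda_j\le1$
for~$i\ne j$. We define
\begin{align*}
  d(L)&=\sum_{i<j}(1-\lambda_i\lambda_j)\;,\\
  \cR(L)&=\frac\kappa4+c\bigl(L^*(R^E+d^E\omega)\bigr)+c(L^*\omega)^2
    +\sum_ic(\iota_{e_i}L^*\omega)^2\quad\in\cA^0\;.
\end{align*}
Since~$m\ge3$, we have~$d(L)=0$ only for~$L=1$. The eigenvalues themselves are
unbounded. However, a product~$\lambda_I$ of~$p\ge2$ eigenvalues with distinct
indices satisfies~$\lambda_I^{p-1}=\prod_{i<j\in I}\lambda_i\lambda_j$, and
hence~$0\le1-\lambda_I\le d(L)$. Only such products occur in~$\cR(L)$, so
\begin{equation}\label{LipFormel}
  \|\cR(L)-\cR(1)\|\le C\,d(L)\;.
\end{equation}
If the tensors~$R^E$, $\omega$ and~$d^E\omega$ change by~$O(\eps)$, then for
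the same reason~$\cR(L)-\cR(1)$ changes by~$O(\eps\,d(L))$. Here and below,
$c$ and~$C$ also denote positive constants that are independent of~$L$ and of
the point.

Now let~$f\colon N\to M$ be admissible and area-nonincreasing. We pull
back~$(E,\nabla^E,\omega)$ to a twisting on~$N$. At a given point, choose
orthonormal frames with~$df(\bar e_i)=\lambda_ie_i$ for~$i\le m$
and~$df(\bar e_i)=0$ for~$i>m$. Sending~$e_i$ to~$\bar e_i$ makes the fibre
of~$SN\otimes f^*E$ a $*$-module over~$\cA$, and~\eqref{BLWFormel} on~$N$
becomes
\begin{equation}\label{MapFormel}
  D^2=\nabla^*\nabla+\frac{\bar\kappa-\kappa\circ f}4+\cR(L)\;.
\end{equation}
Because~$\cA^0$ acts faithfully on~$S\otimes E$, a scalar lower bound
for~$\cR(L)$ on~$S\otimes E$ is also valid on~$SN\otimes f^*E$.

\section{Sharp Families}\label{SharpSect}
We formulate an estimate that implies rigidity, and we show that it is stable
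as long as the kernel stays parallel.

We consider smooth families of twistings on a fixed bundle~$E$, parametrised
by~$t\in[-1,1]^r$, where~$r=0$ is allowed. We write~$\dot D_j$ for the
endomorphism~$\partial D_t/\partial t_j$ at~$t=0$.

\begin{Definition}\label{SharpDef}
  A twisting is {\em strict\/} if~$\cR(L)\ge c$ for all~$L$. A family is
  {\em sharp\/} with {\em kernel\/}~$\psi=(\psi_1,\dots,\psi_k)$ if
  the~$\psi_a$ are pointwise linearly independent homogeneous sections
  of~$S\otimes E$ such that
  \begin{enumerate}
  \item\label{ParCond} $\nabla\psi_a=0$ and~$D\psi_a=0$ at~$t=0$;
  \item\label{CurrentCond} $\<[c(v),\dot D_j]\psi_a,\psi_b\>=0$ for all~$v$,
    $j$, $a$ and~$b$;
  \item\label{EstCond} $\cR_t(L)\ge c\,\bigl(1-P+d(L)+|t|^2\bigr)$ for all~$t$
    and~$L$, where~$P$ is the orthogonal projection onto the span of
    the~$\psi_a$.
  \end{enumerate}
\end{Definition}

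The direct sum of a sharp family and a strict twisting is sharp, with the same
kernel.

\begin{Lemma}\label{RigidLemma}
  Given a sharp family on~$(M,g)$, let~$f$ be admissible and
  area-nonincreasing with~$\bar\kappa\ge\kappa\circ f$. If some~$D_t$ has a
  nonzero kernel on~$N$, then~$\bar\kappa=\kappa\circ f$ and~$f$ is a
  Riemannian submersion.
\end{Lemma}

\begin{proof}
  Let~$D_t\sigma=0$ with~$\sigma\ne0$. By~\eqref{MapFormel},
  \begin{equation*}
    0\ge\int_N\biggl(|\nabla\sigma|^2
      +\Bigl(\frac{\bar\kappa-\kappa\circ f}4+c\,d(L)\Bigr)|\sigma|^2\biggr)\;.
  \end{equation*}
  So~$\sigma$ is parallel and has no zeros. Therefore~$\bar\kappa=\kappa\circ f$
  and~$d(L)=0$ everywhere.
\end{proof}

To compare two metrics on~$M$, we always identify their tangent bundles by the
positive symmetric isometry. Thus~$S$, $\cA$ and~$c$ remain fixed, and only
the connection on~$S$ changes.

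\begin{Lemma}\label{PertLemma}
  Fix a sharp family. Consider a second metric, a second family on the same
  bundle, and homogeneous sections~$\psi'_a$ that satisfy
  conditions~\eqref{ParCond} and~\eqref{CurrentCond} of
  Definition~\ref{SharpDef} for the second family. Suppose that the metrics
  are $\eps$-close in~$C^2$, that~$(\nabla^E_t,\delta_t)$ and their
  $t$-derivatives up to order two are $\eps$-close in~$C^1$, and that~$\psi$
  and~$\psi'$ are $\eps$-close in~$C^0$. If~$\eps$ is small enough, then the
  second family is sharp.
\end{Lemma}

\begin{proof}
  We have~$\cR_t(1)=D_t^2-\nabla_t^*\nabla_t$. Its derivative in the direction
  of a selfadjoint odd operator~$\dot\delta$ is
  \begin{equation}\label{VarFormel}
    \dot\cR=D\dot\delta+\dot\delta D
      +\sum_i(\nabla_i\dot\delta_i+\dot\delta_i\nabla_i)\;.
  \end{equation}
  Condition~\eqref{ParCond} gives~$\cR_0(1)P=0$. Together
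  with~\eqref{GreenFormel}, it also gives
  \begin{equation*}
    \<\dot\cR\psi_a,\psi_b\>
    =\tfrac12\Div\<[c(\punkt),\dot\delta]\psi_a,\psi_b\>\;.
  \end{equation*}
  So condition~\eqref{CurrentCond} implies~$P\,\partial_j\cR_t(1)|_{t=0}\,P=0$.
  The same holds for the second family, with~$\cR'$ and~$P'$.

  At each point choose a unitary~$V=1+O(\eps)$ with~$V^*P'V=P$, and
  put~$\Delta_t(L)=V^*\cR'_t(L)V-\cR_t(L)$. By~\eqref{LipFormel} and the
  sentence following it, $\Delta_t(L)-\Delta_t(1)=O(\eps\,d(L))$. Taylor
  expansion in~$t$ and the identities above give
  \begin{equation*}
    |\<\Delta_t(1)\sigma,\sigma\>|\le C\eps\,\bigl(|(1-P)\sigma|^2
      +|t|\,|\sigma|\,|(1-P)\sigma|+|t|^2|\sigma|^2\bigr)\;.
  \end{equation*}
  Hence~$\Delta_t(L)\ge-C\eps\,(1-P+d(L)+|t|^2)$, and
  condition~\eqref{EstCond} persists.
\end{proof}

\section{The Model Spaces}\label{ModelSect}
We construct sharp families for the metric~$g_0$ of Theorem~\ref{MainThm}.
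Up to the end of Section~\ref{ProofSect}, we assume that~$M=M_1\times M_2$ is
simply connected. We move all symmetric factors of equal rank into~$M_1$. The
irreducible factors of~$M_2$ are then not Hermitian, so their isotropy
representations remain irreducible over~$\C$.

Write~$M_2=G/K$, where~$G$ is simply connected and~$K$ is the fixed group of
an involution~$\vartheta$. We extend~$\nabla'$ to~$M$ by the Levi-Civita
connection of~$M_2$, and denote its torsion by~$T$ and its torsion three-form
by~$\tau$. Let~$H_1$ be the holonomy group of~$M_1$, and put~$H=H_1\times K$.
This connected group acts on a tangent space~$\frp=\frp_1\oplus\frp_2$. We
identify $H$-invariant objects in a fibre with $\nabla'$-parallel objects
on~$M$.

The next lemma uses Nomizu's construction~\cite{Nomizu}; compare~\cite{CS}.

\begin{Lemma}\label{NomizuLemma}
  The space~$\frg_1=\frh_1\oplus\frp_1$ is a Lie algebra with an invariant
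  inner product, such that~$\frh_1$ is a subalgebra of maximal rank
  and~$T(X,Y)=-[X,Y]_{\frp_1}$.
\end{Lemma}

\begin{proof}
  Let~$\bar R$ be the average of~$R'$ at one point over the closure of~$H_1$.
  It is symmetric and nonnegative with image~$\frh_1$, and it satisfies the
  same first Bianchi identity as~$R'$. Define an inner product on~$\frh_1$
  by~$\<\bar R\alpha,A\>_{\frh_1}=\<\alpha,A\>$, and put~$[A,X]=AX$
  and~$[X,Y]=\bar R(X\wedge Y)-T(X,Y)$. The inner product on~$\frg_1$ is then
  invariant. For three vectors in~$\frp_1$, the $\frp_1$-component of the
  Jacobi identity is the Bianchi identity, and the $\frh_1$-component
  expresses that~$\frh_1$ annihilates~$\tau$. The other cases follow from
  invariance.

  If a Cartan subalgebra of~$\frh_1$ annihilated a nonzero vector
  of~$\frp_1$, then the Pfaffian would vanish on~$\frh_1$. So would the Euler
  form of~$\nabla'$, contradicting~$\chi(M_1)\ne0$.
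\end{proof}

In particular, $H_1$ is compact, and~$\frp$ contains no nonzero $H$-invariant
vector. The weights of~$\frp_1\otimes\C$ are roots of~$\frg_1$. They have
multiplicity one, and two of them are proportional only if they agree up to
sign.

Fix a maximal torus of~$H$, and let~$\pm\alpha_1,\dots,\pm\alpha_l$ be the
nonzero weights of~$\frp\otimes\C$, counted with multiplicity. If~$m\ge4$,
then~$l\ge2$. The spinor module decomposes as
\begin{equation*}
  S=\bigoplus_{\nu\in\{\pm1\}^l}S_\nu\;,
\end{equation*}
where~$S_\nu$ has weight~$\frac12\sum\nu_i\alpha_i$, and Clifford
multiplication by a vector changes at most one sign of~$\nu$. We call~$\nu$ a
{\em vertex\/} if~$\nu_i=\operatorname{sign}\ell(\alpha_i)$ for some linear
form~$\ell$. In that case~$S_\nu$ is a full weight space, and we call its
elements {\em vertex spinors.\/} We need two classical facts about the
factors of~$S=S_1\otimes S_2$.
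\begin{enumerate}
\item[(K)] The submodule~$\ker c(\tau)\subset S_1$ is multiplicity free and
  contains all vertex spinors. The extreme weight vectors of its irreducible
  summands are vertex spinors. This is Kostant's description of the kernel of
  the cubic Dirac operator for the trivial representation~\cite{Kostant}.
\item[(P)] The extreme weight vectors of all irreducible submodules of~$S_2$
  are vertex spinors, and the Casimir operator of~$K$ acts on~$S_2$
  by~$|\rho_G|^2-|\rho_K|^2$. This goes back to Parthasarathy;
  see~\cite[Section~9.3]{Wallach}.
\end{enumerate}

Let~$\tilde H\to H$ be the double covering induced by the spin group. By a
{\em module\/} we mean a graded unitary representation~$(F,\pi)$
of~$\tilde H$ on which the nontrivial element of the kernel acts by~$-1$. Its
{\em standard twisting\/} consists of the connection induced by~$\nabla'$
and~$\delta=\frac14c(\tau)$. For this twisting, $\nabla$ is induced
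by~$\nabla'$ on both factors of~$S\otimes F$,
and~$D=\sum c_i\nabla_i-\frac12c(\tau)$. Hence
\begin{equation*}
  \cK_F=\bigl(\ker c(\tau)\subset S\otimes F\bigr)^H
\end{equation*}
consists of parallel harmonic spinors.

At each point write~$R'=\sum_ah_a\otimes h_a$, where the~$h_a$
span~$\frh\subset\Lambda^2\frp$. Put~$C_F=-\sum\pi(h_a)^2$
and~$c_0=\frac\kappa8+\frac1{96}\sum\tau_{ijk}^2$. The curvature formulas
of~\cite[Section~4]{Goette} state that~$c_0-C_S=\frac14c(\tau)^2$ and
\begin{multline}\label{GoetteFormel}
  \cR(L)=-\sum_a\Bigl(\tfrac12c(L^*h_a)+\pi(h_a)\Bigr)^2+(c_0-C_F)\\
    +\frac18\sum_{i,j}(1-\lambda_i^2\lambda_j^2)\,R'_{ijji}
    +\frac1{48}\sum_{i,j,k}(1-\lambda_i^2\lambda_j^2\lambda_k^2)\,\tau_{ijk}^2\;.
\end{multline}
They are derived there for submodules of~$S$, but the computation uses only
that~$F$ has curvature~$\pi(R')$. We call~$F$ {\em small\/} if~$C_F\le c_0$
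everywhere. For example, $S^*$ is small.

\begin{Lemma}\label{StandardLemma}
  If~$F$ is small and~$P_F$ is the projection onto~$\cK_F$, then the standard
  twisting satisfies~$\cR(L)\ge c\,(1-P_F+d(L))$. If~$C_F<c_0$,
  then~$\cK_F=0$.
\end{Lemma}

\begin{proof}
  The first term in~\eqref{GoetteFormel} is nonnegative, and for~$L=1$ its
  kernel consists of the $H$-invariants. On these, $C_F=C_S$.
  So~$\ker\cR(1)=\cK_F$ at every point, which also proves the last claim.

  The sectional curvatures
  are~$\sec_{ij}=R'_{ijji}+\frac14|T(e_i,e_j)|^2\ge0$. Therefore the second
  line of~\eqref{GoetteFormel} is at least~$\Sigma/12$,
  where~$\Sigma=\sum_{i\ne j}(1-\lambda_i\lambda_j)\sec_{ij}$. We
  have~$\sum_j\sec_{ij}>0$ because~$\frh$ does not annihilate~$e_i$.
  Also~$\sum_{i,j\ge2}\sec_{ij}>0$. Otherwise~$\frh\subset e_1\wedge\frp$,
  so~$\dim\frh\le1$, and~$\frp$ would contain an invariant vector. By
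  compactness, both sums are uniformly positive.

  Let~$\lambda_1$ be the largest eigenvalue. If~$\lambda_1\le1$, the first sum
  gives~$1-\lambda_i\le C\Sigma$ for all~$i$. If~$\lambda_1>1$, the second sum
  gives~$1-\lambda_1^{-2}\le C\Sigma$, and the first
  gives~$1-\lambda_1\lambda_i\le C\Sigma$ for~$i\ge2$. Writing
  $\lambda_i\lambda_j=(\lambda_1\lambda_i)(\lambda_1\lambda_j)\lambda_1^{-2}$,
  we get~$d(L)\le C\Sigma$ in both cases.

  Thus~$\cR(L)\ge c\,d(L)$. On the other hand, \eqref{LipFormel}
  gives~$\cR(L)\ge c\,(1-P_F)-C\,d(L)$. A convex combination of these
  inequalities proves the lemma.
\end{proof}

On~$M_2$ we use families of the kind introduced in~\cite{CLTZ} and~\cite{SS}.
We give the details because we need a quantitative estimate. Choose a
$\vartheta$-invariant Cartan subalgebra~$\frt\subset\frg$ such
that~$\frs=\frt\cap\frk$ is a Cartan subalgebra of~$\frk$, and a
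$\vartheta$-invariant Weyl chamber. Then~$\vartheta$ permutes the fundamental
weights, with~$r=\rk G-\rk K$ orbits of length two. Choose one
weight~$\gamma_j$ from each of these orbits, and let~$(V_j,\pi_j)$ be the
corresponding representation of~$G$. Put
\begin{equation*}
  \bar\gamma_j=\tfrac12(\gamma_j+\vartheta\gamma_j)
  \qquad\text{and}\qquad
  \mu=\rho_G-\sum_j\bar\gamma_j\in\frs^*\;.
\end{equation*}
Then~$\mu$ is dominant and regular. The centraliser~$W_\vartheta$
of~$\vartheta$ in the Weyl group~$W_G$ acts on~$\frs$ as a reflection group
containing~$W_K$. Let~$W^1$ be the set of~$w\in W_\vartheta$ for which~$w\mu$
is $K$-dominant. For~$w\in W^1$, the form~$w\rho_G-\rho_K$ is a weight
of~$S_2$, and~$w\bar\gamma_j=w\gamma_j|_\frs$ is a weight of~$K$.
So~$w\mu-\rho_K$ is the highest weight of an irreducible representation~$Y_w$
of the spin double covering of~$K$.

Let~$U\subset\ker c(\tau)\subset S_1$ be irreducible. We grade~$U^*$ so
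that~$\id_U\in S_1\otimes U^*$ is even, and we put
\begin{equation*}
  E_0=U^*\otimes E_2\;,\qquad E_2=Y_w\otimes V_1\otimes\dots\otimes V_r\;,
\end{equation*}
with~$E_2$ even. The {\em model family\/} of type~$(U,w)$ is the standard
twisting on~$E_0$, with the one-form~$X\mapsto\sum t_j\pi_j(X_{\frp_2})$ added
to its connection.

\begin{Proposition}\label{ModelProp}
  The module~$E_0$ is small, and the model family is sharp. Its kernel
  is~$\psi_a=\id_U\otimes\xi_a$, where~$\xi_1,\dots,\xi_k$ is a homogeneous
  basis of~$(S_2\otimes E_2)^K$.
\end{Proposition}

\begin{proof}
  For~$J\subset\{1,\dots,r\}$, let~$F_J$ be the space~$E_0$, with~$K$ now
  acting trivially on the factors~$V_j$ for~$j\notin J$. Every highest weight
  of~$K$ in~$F_J$ has the
  form~$\beta=w\mu-\rho_K+\frac12(\beta'+\vartheta\beta')$, where~$\beta'$ is
  a weight of~$\bigotimes_{j\in J}V_j$. Hence~$\beta+\rho_K$ lies in the
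  convex hull of the $W_G$-orbit of the dominant form
  \begin{equation*}
    \mu+\sum_{j\in J}\bar\gamma_j=\rho_G-\sum_{j\notin J}\bar\gamma_j\;.
  \end{equation*}
  On the corresponding summand, we have~$c_0-C_{F_J}=|\rho_G|^2-|\beta+\rho_K|^2$
  by~(P) and the choice of~$U$. This is nonnegative, and it is positive
  unless~$J=\{1,\dots,r\}$.

  The curvature of~$V_j$ is~$-(1-t_j^2)\,\pi_j([X,Y])$ for~$X$,
  $Y\in\frp_2$. So~$\cR_t(L)$ is a convex combination of the
  operators~$\cR(L)$ of the standard twistings on the~$F_J$, with
  weights~$\prod_{j\in J}(1-t_j^2)\prod_{j\notin J}t_j^2$. The proper
  subsets~$J$ have total weight at least~$\max t_j^2$. Now
  Lemma~\ref{StandardLemma} gives condition~\eqref{EstCond}. The description
  of the kernel follows from~(K). Finally, the expression in
  condition~\eqref{CurrentCond} is an $H$-invariant linear form in~$v$, so it
  vanishes.
\end{proof}

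\section{Index-Theoretical Preliminaries}\label{IndexSect}
We show that the finitely many model families together detect the
$\hat A$-degree. For symmetric spaces and the ordinary degree, the
corresponding result is in~\cite{CLTZ}.

Let~$\C^{1|1}$ have an even basis vector~$e_+$ and an odd basis vector~$e_-$.
We say that a family of twistings, for any metric on~$M$, has
{\em type\/}~$(U,w)$ if its bundle is~$E_0\oplus(F\otimes\C^{1|1})$ for some
module~$F$, and if it is a direct sum of the following form for~$t$ near the
boundary of the cube. On the second summand it is independent of~$t$.
On~$E_0$, it has the connection of the model family, and~$\delta$ is given by
a fixed scalar form.

\begin{Proposition}\label{IndexProp}
  For every admissible map~$f\colon N\to M$ there is a pair~$(U,w)$ such that
  each family of type~$(U,w)$ contains an operator~$D_t$ with nonzero kernel
  on~$N$.
\end{Proposition}

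\begin{proof}
  For~$t_j=\pm1$, the connection on~$G\times_KV_j$ is trivial. The two
  trivialisations differ by the map~$gK\mapsto\pi_j(g\,\vartheta(g)^{-1})$,
  whose odd Chern character we call~$\eta_j$. Gluing opposite faces of the
  cube, we obtain a continuous family of operators over the torus~$T^r$.
  Neither~$\delta$ nor the summand~$F\otimes\C^{1|1}$ affects its index
  in~$K^\bullet(T^r)$. By the family index theorem~\cite{AS}, \cite{APS}, the
  Chern character of the index evaluates on~$[T^r]$ to
  \begin{equation}\label{IndexFormel}
    \pm\Bigl(\hat A(N)\,f^*\bigl(\ch(U^*)\ch(Y_w)\,\eta_1\cdots\eta_r\bigr)\Bigr)[N]\;.
  \end{equation}
  Here the graded Chern characters of modules are defined by their curvature.
  It suffices to show that a linear combination of the classes pulled back
  in~\eqref{IndexFormel} is a nonzero class of pure degree~$m$.

  Since~$c(\tau)$ is odd and invariant, the complement of its kernel
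  contributes nothing to the graded Chern character of~$S_1^*$.
  So~$\sum_U\ch(U^*)$ is the Euler class of~$M_1$ up to sign.

  On~$M_2$ we use Cartan's theorem for symmetric pairs, see~\cite{GHV}. It
  states that
  \begin{equation*}
    H^\bullet(G/K;\R)\cong A\otimes\Lambda(\hat P)\;,\qquad
    A=\R[\frs]^{W_K}\big/\bigl(\R[\frt]^{W_G}_+|_\frs\bigr)\;,
  \end{equation*}
  where~$\hat P$ is an $r$-dimensional space of primitive classes of~$G$, and
  that pullback to~$G$ is the projection onto~$\Lambda(\hat P)$. By Hodgkin's
  theorem~\cite{Hodgkin}, the odd Chern characters~$x(V)$ of the fundamental
  representations form a basis of the primitive classes of~$G$. The
  class~$\eta_j$ pulls back to~$x(V_j)-x(\vartheta^*V_j)$, so these pullbacks
  form a basis of~$\hat P$. Hence~$e\,\eta_1\cdots\eta_r$ is a nonzero top
  class of~$M_2$ whenever~$e$ is a nonzero element of top degree in~$A$.

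  The restriction~$\R[\frt]^{W_G}\to\R[\frs]^{W_\vartheta}$ is
  onto~\cite{Springer}. So~$A$ is the $W_K$-invariant part of the coinvariant
  algebra of~$W_\vartheta$. Let~$\Delta_\vartheta$ and~$\Delta_K$ be the
  products of the positive roots of the two reflection groups.
  Then~$\Delta_\vartheta/\Delta_K$ is a nonzero element of top degree in~$A$.
  Because~$\mu$ is regular, Weyl's character formula gives
  \begin{equation*}
    \sum_{w\in W^1}\det(w|_\frs)\ch(Y_w)
    =\frac{\Delta_\vartheta}{\Delta_K}\cdot u
  \end{equation*}
  for a $W_K$-invariant power series~$u$ with~$u(0)\ne0$. We take this class
  for~$e$.
\end{proof}

\section{Enlarging the Twisting Bundle}\label{EnlargeSect}
We now modify the model families so that their kernels can follow a
deformation of the metric. In this section the metric is~$g_0$, we
assume~$m\ge4$, and all constructions are $H$-invariant. We fix a smooth
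function~$\zeta(t)$ that equals~$1$ near~$t=0$ and vanishes near the boundary
of the cube.

Given a twisting and sections~$\phi=(\phi_1,\dots,\phi_k)$ of~$S\otimes E$, we
define two maps from~$(\C\oplus T_\C M)\otimes\C^k$ to~$S\otimes E$ by
\begin{align*}
  \sI_\phi\bigl((z,v)\otimes\epsilon_a\bigr)&=(z+c(v))\,\phi_a\;,\\
  \sJ_\phi\bigl((z,v)\otimes\epsilon_a\bigr)
    &=(z-c(v))\,D\phi_a-2\nabla_v\phi_a\;,
\end{align*}
where~$(\epsilon_a)$ is the standard basis of~$\C^k$. For a family, we use the
twisting at~$t=0$. We write~$\cW_\phi=\im\sI_\phi$. The~$\phi_a$ are parallel
and harmonic if and only if~$\sJ_\phi=0$. By~\eqref{GreenFormel}, we
have~$\sJ_\phi b=D(\sI_\phi b)$ at a point where~$b$ is parallel. In
particular,
\begin{equation}\label{ChangeFormel}
  \text{adding }\delta'\text{ to }\delta\text{ changes }\sJ_\phi
  \text{ into }\sJ_\phi+\delta'\,\sI_\phi\;.
\end{equation}

We first explain how to remove constant terms. Call a
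subspace~$\cW\subset S\otimes E$ {\em thin\/} if~$E$ is spanned by homogeneous
vectors~$y$ such that~$s\otimes y\perp\cW$ for some spinor~$s\ne0$.

\begin{Lemma}\label{ConstLemma}
  Let~$\cW\subset S\otimes E$ and~$\cW'\subset S\otimes E'$ be graded
  subspaces. Assume that~$\cW$ is thin and that~$\cW'$ contains no nonzero
  decomposable tensor. Then every odd map~$Y\colon E\to E'$ is the constant
  term of an odd operator~$X\colon S\otimes E\to S\otimes E'$ with~$X\cW=0$
  and~$X^*\cW'=0$. The conclusion remains true for nearby graded subspaces,
  with~$X$ linear in~$Y$ and smooth in the subspaces.
\end{Lemma}

\begin{proof}
  Let~$Q$ and~$Q'$ be the projections onto~$\cW^\perp$ and~$\cW'^\perp$. We
  claim that the map sending an odd operator~$X_0$ to the constant term
  of~$Q'X_0Q$ is onto. An odd map~$Y$ orthogonal to its image
  satisfies~$Q'(1\otimes Y)Q=0$. If~$0\ne s\otimes y\perp\cW$, this
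  gives~$s\otimes Yy\in\cW'$, so~$Yy=0$. Thus~$Y=0$, which proves the claim.
  Surjectivity is an open condition, and we take the preimage of least norm.
\end{proof}

\begin{Lemma}\label{ThinLemma}
  Let~$F$ be a module and let~$\phi_a\in\cK_F$. Then~$\cW_\phi$ is thin, and
  there is no nonzero graded submodule~$F'$
  with~$S\otimes F'\subset\cW_\phi$.
\end{Lemma}

\begin{proof}
  Let~$y$ be an extreme weight vector of a homogeneous irreducible submodule
  of~$F$. By~(K) and~(P), the contractions of all~$\phi_a$ with~$y$ lie in a
  single space~$S_\nu$. Since~$l\ge2$, we can choose~$\nu'$ that differs
  from~$\nu$ in two signs. Then~$S_{\nu'}\otimes y\perp\cW_\phi$. The
  translates of such vectors~$y$ span every graded submodule, and~$\cW_\phi$
  is invariant. Both claims follow.
\end{proof}

Next we construct strict twistings. Let~$\frn\subset\frp_1\otimes\C$ be an
$H$-invariant isotropic subspace, possibly zero, with unitary basis~$(n_i)$.
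The operator
\begin{equation*}
  \cN=\frac12\sum_ic(n_i)^*c(n_i)
\end{equation*}
is invariant and has nonnegative integer eigenvalues. Clifford multiplication
by~$\frn$ lowers the eigenvalue by one, multiplication by~$\bar\frn$ raises it
by one, and vectors orthogonal to~$\frn\oplus\bar\frn$ preserve it. Let~$\sz$
be the grading operator of~$\C^{1|1}$, and let~$\sx$ exchange~$e_+$ and~$e_-$.

\begin{Lemma}\label{StrictLemma}
  Let~$F$ be a small module. Put~$\Pi=0$, or, provided that~$\cN=1$
  on~$\cK_F$, let~$\Pi$ be the projection onto~$\ker\cN$. Then there is an
  invariant selfadjoint element~$B\in\cA^0$ without constant term that agrees
  with~$1-\Pi$ on~$\cK_F+c(\frp)\cK_F$. For small~$\eta>0$, the standard
  twisting on~$F\otimes\C^{1|1}$ becomes strict if we add~$\eta\,B\otimes\sx$
  to~$\delta$.
\end{Lemma}

\begin{proof}
  Let~$Q\in\cA^0$ be the projection onto the orthogonal complement
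  of~$\cW=\cK_F+c(\frp)\cK_F$, and let~$q\ge0$ be its constant term. The
  kernel of~$q$ is a graded submodule with~$S\otimes\ker q\subset\cW$,
  so~$q$ is invertible by Lemma~\ref{ThinLemma}. Being even and invariant, $q$
  preserves~$\cW$. Hence~$q^{-1/2}Qq^{-1/2}$ vanishes on~$\cW$ and has
  constant term~$1$. The constant term of~$1-\Pi$ is a scalar~$b$, and we put
  \begin{equation*}
    B=1-\Pi-b\,q^{-1/2}Qq^{-1/2}\;.
  \end{equation*}

  Let~$\dot\delta=B\otimes\sx$.
  Then~$\dot\delta_v=-\frac12[c(v),B]\otimes\sz\sx$. For~$\phi\in\cK_F$, we
  have~$B\phi=\phi$ and~$[c(v),B]\phi=\Pi c(v)\phi$. If~$\Pi\ne0$, then
  \begin{equation*}
    \sum_i|\Pi c_i\phi|^2=\sum_i|c(n_i)\phi|^2=2\<\cN\phi,\phi\>=2|\phi|^2\;.
  \end{equation*}
  So in both cases, all~$\sigma\in\cK_F\otimes\C^{1|1}$ satisfy
  \begin{equation*}
    \Bigl\<\Bigl(\dot\delta^2+\sum_i\dot\delta_i^2\Bigr)\sigma,\sigma\Bigr\>
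    =|\dot\delta\sigma|^2-\sum_i|\dot\delta_i\sigma|^2\ge\frac12\,|\sigma|^2\;.
  \end{equation*}
  The operator on the left is the coefficient of~$\eta^2$ in the new~$\cR(1)$.

  The coefficient of~$\eta$ is given by~\eqref{VarFormel}, and it
  annihilates~$\sigma$. Indeed, $\dot\delta\sigma$ is again harmonic.
  Moreover, the one-form~$v\mapsto\dot\delta_v\sigma$ is $\nabla'$-parallel,
  so its divergence vanishes because the torsion is alternating. Let~$P$ be
  the projection onto~$\cK_F\otimes\C^{1|1}$. Lemma~\ref{StandardLemma}
  and the remark after~\eqref{LipFormel} now give
  \begin{equation*}
    \cR(L)\ge(c-C\eta)\bigl(1-P+d(L)\bigr)+\frac{\eta^2}4\,P\;.\qedhere
  \end{equation*}
\end{proof}

\begin{Lemma}\label{GraftLemma}
  Consider a sharp family on~$E$ with kernel~$\psi$, and a strict twisting
  on~$E'$ with sections~$\phi_a$ of the same parities as the~$\psi_a$. Suppose
  that~$X\colon S\otimes E\to S\otimes E'$ is odd, has no constant term, and
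  satisfies
  \begin{equation*}
    X\,\sI_\psi=\sJ_\phi\qquad\text{and}\qquad X^*\,\sI_\phi=0\;.
  \end{equation*}
  If we add~$-\eps\,\zeta(t)(X+X^*)$ to the direct sum, with~$\eps>0$ small,
  we obtain a sharp family with kernel~$\psi+\eps\phi$.
\end{Lemma}

\begin{proof}
  By~\eqref{ChangeFormel}, the new family has
  \begin{equation*}
    \sJ_{\psi+\eps\phi}=\eps\sJ_\phi-\eps X\sI_\psi-\eps^2X^*\sI_\phi=0\;.
  \end{equation*}
  The operators~$\dot D_j$ are unchanged and vanish on~$S\otimes E'$, so
  condition~\eqref{CurrentCond} still holds. We conclude by
  Lemma~\ref{PertLemma}.
\end{proof}

For an increasing multi-index~$I$, let~$c_I$ be the corresponding product of
the~$c_i$.

\begin{Proposition}\label{FreeProp}
  For each pair~$(U,w)$ there is a sharp family of type~$(U,w)$ on a
  module~$E\oplus E'$, with~$E_0\subset E$ and $H$-invariant
  kernel~$\psi_a=\psi^0_a+\eps\phi_a$, where~$\psi_a^0\in S\otimes E$
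  and~$\phi_a\in S\otimes E'$, such that
  \begin{enumerate}
  \item the vectors~$c_I\phi_a$, for all~$I$ and~$a$, are orthonormal;
  \item $\cW_\psi$ is thin and contains no nonzero decomposable tensor;
  \item the operators~$\dot D_j$ vanish on the complement of~$S\otimes E_0$
    and take values in~$S\otimes E_0$.
  \end{enumerate}
\end{Proposition}

\begin{proof}
  {\em Step 1. We make~$\sI_\psi$ injective.\/}
  Suppose that we have a sharp family on~$E=E_1\otimes E_2$ with
  kernel~$\psi_a=\Psi\otimes\xi_a$, where~$\Psi\in S_1\otimes E_1$ is nonzero,
  even, invariant and annihilated by~$c(\tau)$. The model family has this
  form. Let
  \begin{equation*}
    \frn=\{\,v\in\frp_1\otimes\C\mid c(v)\Psi=0\,\}\;.
  \end{equation*}
  This subspace is invariant and isotropic. We claim
  that~$\ker\sI_\psi=\frn\otimes\C^k$. The kernel is a submodule, so it splits
  along~$\C$, $\frp_1\otimes\C$ and the complexified irreducible summands
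  of~$\frp_2$. It has no component along~$\C$. A component along one of the
  last summands would contain a vector~$v\otimes\epsilon\ne0$ with~$v$ real,
  which is impossible because~$c(v)$ is invertible. This proves the claim.

  Assume that~$\frn\ne0$. It is a sum of root spaces. Some contraction
  of~$\Psi$ with an extreme weight vector of~$E_1$ is a nonzero vertex
  spinor, belonging to a linear form~$\ell$. It is annihilated by~$\frn$,
  so~$\ell$ is positive on all roots of~$\frn$. Move~$\ell$ to~$-\ell$ in such
  a way that the signs~$\nu_i$ change one at a time, and stop as soon as one
  root of~$\frn$ has become negative. The corresponding vertex spinor
  has~$\cN=1$. By~(K), it generates an irreducible
  submodule~$U'\subset\ker c(\tau)$, and~$\cN=1$ on all of~$U'$.

  Grade~$U'^*$ so that~$\Phi=\id_{U'}$ is even. The
  module~$F=U'^*\otimes E_2$ is small, and~$\cK_F$ is spanned by the
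  vectors~$\Phi\otimes\xi_a$. Take the strict twisting
  on~$F\otimes\C^{1|1}$ from Lemma~\ref{StrictLemma}, with~$\Pi$ the
  projection onto~$\ker\cN$, and put~$\phi_a=\Phi\otimes\xi_a\otimes e_+$.
  By~\eqref{ChangeFormel},
  \begin{equation*}
    \sJ_\phi\bigl((z,v)\otimes\epsilon_a\bigr)
    =\eta\,(1-\Pi)(z+c(v))(\Phi\otimes\xi_a)\otimes e_-\;.
  \end{equation*}
  This vanishes on~$\frn\otimes\C^k=\ker\sI_\psi$. So there is an odd
  operator~$X\colon S\otimes E\to S\otimes F\otimes e_-$
  with~$X\sI_\psi=\sJ_\phi$. We remove its constant term by
  Lemmas~\ref{ThinLemma} and~\ref{ConstLemma}, with~$\cW'=0$. We
  have~$X^*\sI_\phi=0$ because~$\cW_\phi$ lies in the summand belonging
  to~$e_+$.

  Lemma~\ref{GraftLemma} yields a sharp family of the same form as before,
  with~$\Psi$ replaced by~$\Psi+\eps\,\Phi\otimes e_+$. The new space~$\frn$
  consists of those elements of the old one that annihilate~$\Phi$. It is
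  strictly smaller because~$\cN\Phi=\Phi$. After finitely many steps, we
  reach a sharp family on a module~$E$ whose kernel~$\psi^0$ lies in~$\cK_E$
  and has~$\sI_{\psi^0}$ injective.

  \smallskip
  {\em Step 2. We add the component~$\phi$.\/}
  If~$m$ is even, let~$\hat S=S^*$, graded by chirality, and
  let~$\phi^\circ\in S\otimes\hat S$ be the identity, normalised to length
  one. If~$m$ is odd, let~$\hat S=S^*\otimes\C^{1|1}$, and let~$\phi^\circ$ be
  the normalisation of~$\id\otimes(e_++e_-)$. Taking traces, we see that the
  vectors~$c_I\phi^\circ$ are orthonormal. Put~$F=\hat S\otimes\C^k$. We
  give~$\epsilon_a$ the parity of~$\psi^0_a$ if~$m$ is even, and even parity
  otherwise. On~$E'=F\otimes\C^{1|1}$, take the strict twisting of
  Lemma~\ref{StrictLemma} with~$\Pi=0$, and
  put~$\phi_a=\phi^\circ\otimes\epsilon_a\otimes e_+$. Then~(1) holds.

  As a matrix on~$S$, the tensor~$(z+c(v))\phi^\circ$ is given by multiples
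  of~$z+\gamma(v)\Gamma_S$ if~$m$ is even, where~$\Gamma_S$ is the chirality
  operator, and of~$z\pm\gamma(v)$ if~$m$ is odd. A nonzero matrix of this
  form has rank at least~$\frac12\dim S\ge2$. So~$\cW_\phi$ contains no
  nonzero decomposable tensor.

  Up to a term in the summand belonging to~$e_-$, we have
  \begin{equation*}
    \sJ_\phi\bigl((z,v)\otimes\epsilon_a\bigr)
    =-\tfrac12\,(z-c(v))\,c(\tau)\,\phi_a\;.
  \end{equation*}
  The product of~$c(\tau)$ with a Clifford element of degree at most two has
  no scalar part. By~(1), it follows that~$\im\sJ_\phi\perp\cW_\phi$.
  Define~$X=\sJ_\phi\sI_{\psi^0}^{-1}$ on~$\cW_{\psi^0}$ and~$X=0$ on the
  orthogonal complement. Then~$X^*\sI_\phi=0$. We remove the constant term by
  Lemmas~\ref{ThinLemma} and~\ref{ConstLemma}, with~$\cW'=\cW_\phi$, and apply
  Lemma~\ref{GraftLemma}.

  It remains to check~(2), since~(3) and the type are preserved in each step.
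  The projection of~$\cW_\psi$ to~$\cW_\phi$ is injective and preserves
  decomposability, so~$\cW_\psi$ contains no nonzero decomposable tensor. For
  thinness, the summand~$E$ is handled by Lemma~\ref{ThinLemma}. The
  summand~$E'$ has a homogeneous basis of vectors~$y$ such that all
  contractions of the~$\phi_a$ with~$y$ lie in a single space~$S_\nu$, and the
  same argument applies.
\end{proof}

\section{Proof of the Scalar Curvature Estimate}\label{ProofSect}
We let the metric vary, and prove Theorem~\ref{MainThm}.

For sections~$\psi_a$ of~$S\otimes E$, we define differential
forms~$\beta_p^{ab}$ of degree~$p$ by
\begin{equation*}
  \beta_p^{ab}(v_1,\dots,v_p)=\<c(v_1\wedge\dots\wedge v_p)\,\psi_a,\psi_b\>\;.
\end{equation*}

\begin{Lemma}\label{SymmLemma}
  Assume that all~$\beta_0^{ab}$ are constant and all~$\beta_1^{ab}$ vanish.
  Then~$\sI_\psi^*\sJ_\psi$ is selfadjoint if and only if all~$\beta_2^{ab}$
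  and~$\beta_3^{ab}$ are coclosed.
\end{Lemma}

\begin{proof}
  By~\eqref{GreenFormel}, at a point where~$b$ and~$b'$ are parallel,
  \begin{equation*}
    \<\sJ_\psi b,\sI_\psi b'\>-\<\sI_\psi b,\sJ_\psi b'\>
    =\Div\<c(\punkt)\,\sI_\psi b,\sI_\psi b'\>\;.
  \end{equation*}
  If neither, one or both of~$b$ and~$b'$ lie in~$TM\otimes\C^k$, the others
  lying in~$\C\otimes\C^k$, then the right hand side is zero, a component
  of~$d^*\beta_2$, or a component of~$d^*\beta_3$, respectively. All
  components occur in this way.
\end{proof}

\begin{Proposition}\label{OpenProp}
  For each pair~$(U,w)$, every metric~$g$ that is sufficiently $C^2$-close
  to~$g_0$ admits a sharp family of type~$(U,w)$.
\end{Proposition}

\begin{proof}
  Assume first that~$m\ge4$, and fix the family of
  Proposition~\ref{FreeProp}. Its forms~$\beta_0$ are constant, and its
  forms~$\beta_1$ vanish, by $H$-invariance. Since~$\sJ_\psi=0$, the
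  forms~$\beta_2$ and~$\beta_3$ are $g_0$-coclosed by Lemma~\ref{SymmLemma}.
  We now pass to a metric~$g$ with~$\|g-g_0\|_{C^2}=\varrho$ small, and keep
  the connections~$\nabla^E_t$ and the endomorphisms~$\delta_t$.

  We begin by adjusting the sections. Write~$c_I^*=s_Ic_I$ with~$s_I=\pm1$,
  so that~$c_I^2=s_I$. Consider arrays~$x=(x_I^{ab})$ with~$|I|\le3$
  and~$\overline{x_I^{ab}}=s_Ix_I^{ba}$. If~$m$ is even, we also require
  that~$x_I^{ab}=0$ unless~$c_I\psi_a$ and~$\psi_b$ have the same parity. The
  components of the forms~$\beta_p$ make up such an array. Put
  \begin{equation*}
    \phi'_a=\phi_a+\frac12\sum_{I,b}s_I\,x_I^{ab}\,c_I\phi_b\;.
  \end{equation*}
  By Proposition~\ref{FreeProp}~(1),
  \begin{equation*}
    \<c_I\phi'_a,\phi'_b\>=\<c_I\phi_a,\phi_b\>+x_I^{ab}+O(|x|^2)\;.
  \end{equation*}
  By the inverse function theorem, we can therefore prescribe the
  forms~$\beta'_p$ of~$\psi'_a=\psi_a^0+\eps\phi'_a$, taken with respect
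  to~$g$, near their original values. We choose
  \begin{equation*}
    \beta'_0=\beta_0\;,\qquad\beta'_1=0\;,\qquad
    *_g\beta'_2=*_{g_0}\beta_2\;,\qquad *_g\beta'_3=*_{g_0}\beta_3\;.
  \end{equation*}
  Then~$\beta'_2$ and~$\beta'_3$ are $g$-coclosed. The value of~$\psi'$ at a
  point depends smoothly on the value of~$g$ at that point.
  So~$\psi'-\psi=O(\varrho)$ in~$C^2$, and~$\sJ_{\psi'}=O(\varrho)$ in~$C^1$.

  Next we adjust the operator. The map~$\sI_{\psi'}$ is injective. Let~$\Theta$
  be the projection onto its image, and
  put~$Z=\sJ_{\psi'}\sI_{\psi'}^{-1}\Theta$. This operator is odd,
  and~$\Theta Z$ is selfadjoint by Lemma~\ref{SymmLemma}. Hence
  \begin{equation*}
    \delta'=-(Z+Z^*-\Theta Z)
  \end{equation*}
  is odd and selfadjoint, and~$\delta'\,\sI_{\psi'}=-\sJ_{\psi'}$. By
  Proposition~\ref{FreeProp}~(2) and Lemma~\ref{ConstLemma}, there is an odd
  operator~$X$ with the same constant term as~$\delta'$ such that both~$X$
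  and~$X^*$ vanish on~$\cW_{\psi'}$. We subtract~$\frac12(X+X^*)$
  from~$\delta'$. Now~$\delta'$ has no constant term, and it is still
  of size~$O(\varrho)$ in~$C^1$.

  Finally, let~$\theta_j$ be the operator~$\dot D_j$ for~$g_0$ minus the one
  for~$g$. It is Clifford multiplication by a one-form of size~$O(\varrho)$
  in~$C^1$. We replace~$\delta_t$ by
  \begin{equation*}
    \delta_t+\zeta(t)\Bigl(\delta'+\sum_jt_j\,\theta_j\Bigr)\;.
  \end{equation*}
  The new family has type~$(U,w)$. By~\eqref{ChangeFormel}, the
  sections~$\psi'_a$ are parallel and harmonic at~$t=0$. The
  operators~$\dot D_j$ are the same as for~$g_0$. They only involve the
  summand~$S\otimes E_0$, where~$\psi'$ and~$\psi$ agree, so
  condition~\eqref{CurrentCond} of Definition~\ref{SharpDef} holds. By
  Lemma~\ref{PertLemma}, the new family is sharp for small~$\varrho$.

  If~$m=3$, then~$M$ is a round sphere, and we use the model family itself.
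  Here~$E_0\cong S^*$ is even, so there are no constant terms. The kernel
  is~$\psi=\id_S$, and~$\sI_\psi$ is bijective. For every metric, $\beta_0$ is
  constant, $\beta_1$ and~$\beta_2$ vanish, and~$\beta_3$ is a constant
  multiple of the volume form. So the argument above works with~$\psi'=\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
  Let~$M$ be simply connected. There are finitely many pairs~$(U,w)$, so some
  $C^2$-neighbourhood of~$g_0$ satisfies Proposition~\ref{OpenProp} for all of
  them. Let~$g$ lie in this neighbourhood, and let~$f$ be admissible and
  area-nonincreasing with~$\bar\kappa\ge\kappa\circ f$. By
  Proposition~\ref{IndexProp}, one of the sharp families for~$g$ contains an
  operator with nonzero kernel on~$N$. Lemma~\ref{RigidLemma} gives the claim.

  In general, the universal covering~$\tilde M\to M$ is finite. Its pullback
  to~$N$ maps to~$\tilde M$ with the same $\hat A$-degree as~$f$. We apply the
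  simply connected case to a component on which this degree is nonzero.
\end{proof}

\section{Normal Homogeneous Spaces}\label{HomoSect}
We deduce Corollary~\ref{HomoCor}. For its second part, we lift the comparison
to the group~$G$. Lifting along a fibration with totally geodesic fibres was
used for scalar curvature comparison by Kramer~\cite{Kramer}.

\begin{proof}[Proof of Corollary~\ref{HomoCor}]
  The reductive connection of a normal metric has parallel and alternating
  torsion and a nonnegative curvature operator, see~\cite[Section~6]{Goette}.
  Its curvature is parallel, so the image of the curvature operator is the
  holonomy algebra. If~$\rk G=\rk H$, then the universal covering is compact
  with positive Euler number. So~(1) follows from Theorem~\ref{MainThm}.

  Now let~$G$ be semisimple, equipped with the bi-invariant metric that
  induces~$g_0$. Let~$\theta$ be the $\frh$-component of the Maurer-Cartan
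  form. It is a connection on~$p\colon G\to M$, with curvature~$\Omega$. For a
  metric~$g$ on~$M$, put~$\hat g=p^*g+|\theta|^2$. If~$g$ is close to~$g_0$,
  then~$\hat g$ is close to the bi-invariant metric. By
  Theorem~\ref{MainThm}, it is strongly area-extremal in the sense of Gromov.

  Let~$f\colon N\to M$ be admissible with~$\bar g\ge f^*g$
  and~$\bar\kappa\ge\kappa\circ f$. Consider the principal
  bundle~$\bar p\colon\hat N=f^*G\to N$ and the induced
  map~$\hat f\colon\hat N\to G$. We give~$\hat N$ the
  metric~$\bar p^*\bar g+|\hat f^*\theta|^2$. The vertical tangent bundles are
  trivial. So~$\hat f$ respects~$w_2$, and integration over the fibres shows
  that its $\hat A$-degree is that of~$f$ up to sign. We restrict~$\hat f$ to
  a component on which it is admissible.

  The singular values of~$d\hat f$ are those of~$df$, which
  satisfy~$\lambda_i\le1$, together with~$1$ in the vertical directions.
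  Hence~$\hat f$ is area-nonincreasing. By O'Neill's formula for connection
  metrics~\cite[Chapter~9]{Besse}, the scalar curvatures of~$\hat N$
  and~$(G,\hat g)$ satisfy
  \begin{equation*}
    \kappa_{\hat N}-\kappa_{\hat g}\circ\hat f
    =(\bar\kappa-\kappa\circ f)\circ\bar p
      +\frac14\sum_{i\ne j}(1-\lambda_i^2\lambda_j^2)\,|\Omega(e_i,e_j)|^2
    \ge0\;.
  \end{equation*}
  Therefore equality holds, and~$\hat f$ is a Riemannian submersion. It
  follows that~$\bar\kappa=\kappa\circ f$ and that~$f$ is a Riemannian
  submersion.
\end{proof}

\end{document}
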